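\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Pc}{{\mathbf P}_c}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\sE}{{\mathsf E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Asymptotics of small nonlinear Dirac waves\\ without the Fermi golden rule}
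\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a nonlinear Dirac equation on $\R^3$, with analytic potential and nonlinearity, whose linear part has two simple eigenvalues, regular thresholds, and no harmonic exactly at a threshold. We prove that every small solution is global and splits asymptotically into a free wave and an exact localized solution. The latter is either a standing wave or a quasi-periodic solution with two frequencies. No Fermi golden rule is assumed, at any order. Its role is played by the Noetherian property of the ring of convergent power series.

We also show that the quasi-periodic case occurs for the cubic Soler nonlinearity, which answers a question of Boussaid. The same resolution theorem holds for the nonlinear Schr\"odinger equation with two bound states.
\end{abstract}

\section*{Introduction}

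This paper describes the long time behaviour of all the small solutions of a nonlinear Dirac equation with a trapping potential.

A branch of small standing waves bifurcates from each simple eigenvalue of the linear part. When there are two eigenvalues, the linear equation also has quasi-periodic solutions, and one wants to know what the nonlinearity does to them. It creates harmonics, infinitely many of which lie in the continuous spectrum. These are expected to radiate until at most one of the two modes is left. The \emph{Fermi golden rule} is the hypothesis that the first radiated amplitudes do not vanish at leading order. When the eigenvalues are close, it concerns coefficients of high order in a normal form and is very hard to check. It can also be false. Our aim is to find what happens without it.

\bigskip

The equation is
\begin{equation}
\ii\partial_t\psi=(D_m+V)\psi+\nabla F(\psi),\qquad \psi(t,x)\in\C^4,\quad x\in\R^3.
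\tag{NLDE}\label{NLD}
\end{equation}
Here $D_m=-\ii\alpha\cdot\nabla+m\beta$ with $m>0$, and $\alpha_1,\alpha_2,\alpha_3,\beta$ are anticommuting hermitian $4\times4$ matrices of square $1$. The potential $V$ is hermitian, the real function $F$ is gauge invariant, and the gradient is taken in $\C^4=\R^8$.

Boussaid \cite{Bou06} studied \eqref{NLD} when $D_m+V$ has two nearby simple eigenvalues $\lambda_0<\lambda_1$. He constructed a manifold of data, of real codimension two, whose solutions relax to the standing waves associated with $\lambda_0$. He expected relaxation to fail for some data outside this manifold, and noted that no counterexample was known \cite[Section 5]{Bou06}.

We treat a full neighbourhood of the origin, for analytic $V$ and $F$. The small solutions which stay localized form invariant tori, indexed by a real analytic subset $\cV$ of the plane of the two actions. The coordinate axes belong to $\cV$ and give the standing waves. Every small solution converges to one of these tori, up to a free wave. Thus relaxation to standing waves holds exactly when there is no small quasi-periodic solution. We then give potentials satisfying the hypotheses of \cite{Bou06} for which $\cV$ is a full neighbourhood of the origin.

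To our knowledge, this is the first description of all small solutions with two bound states, in the continuum, which remains valid when the golden rule fails at every order. For \eqref{NLD}, even the global existence of these solutions is new.

\bigskip

For the Schr\"odinger equation with one eigenvalue, relaxation is due to Soffer and Weinstein \cite{SW90}, Pillet and Wayne \cite{PW97}, and Gustafson, Nakanishi and Tsai \cite{GNT04}. The nonlinear golden rule was introduced by Sigal \cite{Sig93} and used by Buslaev and Perelman \cite{BP95} and by Soffer and Weinstein \cite{SW99}. Two eigenvalues were treated by Tsai and Yau \cite{TY02} and Soffer and Weinstein \cite{SW04}, and any finite number by Cuccagna and Maeda \cite{CM15,CM21}. All these results with several modes assume a golden rule. For the Klein--Gordon equation, Bambusi and Cuccagna \cite{BaCu11} showed that it holds for generic nonlinearities. Without such a hypothesis one cannot expect more than Soffer's conjecture \cite{Sof06} that localized solutions are almost periodic in time. Our results confirm this conjecture in the regime we consider.

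The energy of \eqref{NLD} is unbounded in both directions and controls no norm, so that even orbital stability has to be obtained from dispersion. After \cite{Bou06,Bou08}, nonlinear stability results were proved in \cite{BoCu12,PS12,CPS17}; the spectral theory is presented in \cite{BoCo19}. The closest earlier work is that of Cuccagna and Tarulli \cite{CT16}. They prove that small solutions converge to standing waves, for Soler nonlinearities and Schwartz potentials with finitely many simple eigenvalues. They assume a golden rule, their hypothesis (H5), and they need it for global existence as well.

\bigskip

Our proof rests on a profile which is exact to all orders. Approximate profiles of finite order were introduced by Cuccagna and Maeda \cite{CM21}. On the lattice, Maeda \cite{Mae17} constructed exact two-frequency solutions in a situation where no harmonic meets the continuous spectrum. Here infinitely many harmonics meet it. We construct a localized profile, analytic in the two amplitudes, which solves the equation up to a \emph{defect}. The defect is bounded by a very strong norm of the radiated amplitudes, whereas conservation of charge controls only a weak norm of them. The two norms turn out to be comparable, because the ideal generated by the amplitudes is finitely generated. This is the idea of Bautin \cite{Bau52} in the centre-focus problem. As a result the defect is square integrable in time along every small solution, whatever its zero set may be.

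Section \ref{S:main} contains the assumptions and the statements. In Section \ref{S:div} we divide by $\tau-D_m-V$, with remainder, for $\tau$ in the continuous spectrum; the tool is H\"ormander's estimate for $\bar\partial$. Section \ref{S:profile} constructs the profile and bounds its defect. Section \ref{S:stab} proves the resolution theorem, and Section \ref{S:ex} gives the example. The Schr\"odinger equation is treated in the appendix.

\section{Main results}\label{S:main}

\subsection{Assumptions and linear decay}

We write $\la x\ra=(1+|x|^2)^{1/2}$, $\|f\|_{H^j_\sigma}=\|\la x\ra^\sigma f\|_{H^j}$ and $L^2_\sigma=H^0_\sigma$. The scalar product of $L^2$ is antilinear in its first argument. We set $H=D_m+V$.

\begin{assumption}\label{A1}
The potential $V$ is smooth, with values in the hermitian matrices. The map $s\mapsto V(s\,\cdot)$ extends holomorphically to a complex disc centred at $1$, and for some $a>0$ and all multi-indices $\gamma$,
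\[
|\partial_x^\gamma [V(sx)]|\le C_\gamma e^{-a|x|}
\]
uniformly on this disc.
\end{assumption}

Examples are the potentials whose entries are polynomials times $e^{-|x|^2}$ or $e^{-\la x\ra}$. No symmetry and no smallness are required.

\begin{assumption}\label{A2}
The thresholds are regular: the equations $H\psi=\pm m\psi$ have no nonzero solution in $L^2_{-1}$.
\end{assumption}

\begin{assumption}\label{A3}
The operator $H$ has exactly two eigenvalues $\lambda_0<\lambda_1$. They are simple and lie in $(-m,m)$. With $\Omega=\lambda_1-\lambda_0$,
\[
\tau_n:=\lambda_0+n\Omega\neq\pm m\qquad\text{for all }n\in\Z.
\]
\end{assumption}

We denote by $\phi_0,\phi_1$ normalized eigenvectors and by $\Pc$ the projector onto their orthogonal complement. We say that $n$ is \emph{radiating} if $|\tau_n|>m$. All but finitely many integers are radiating.

\begin{assumption}\label{A4}
The function $F$ is real valued and real analytic near $0\in\C^4=\R^8$. It satisfies $F(\psi)=O(|\psi|^4)$ and $F(e^{\ii\theta}\psi)=F(\psi)$ for $\theta\in\R$.
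\end{assumption}

These four assumptions are in force in Sections \ref{S:main}--\ref{S:stab}. The only decay estimate that we need for $H$ is the following one.

\begin{proposition}[Local decay, {\cite[Theorem 1.1]{Bou06}}]\label{P:decay}
For each integer $j\ge0$,
\[
\|e^{-\ii tH}\Pc\|_{H^j_3\to H^j_{-3}}\le C_j\la t\ra^{-3/2}.
\]
The same holds for $e^{-\ii tD_m}$.
\end{proposition}

The reference gives $j=0$. The general case follows because $\|f\|_{H^j_\sigma}$ is equivalent to $\sum_{i\le j}\|H^if\|_{L^2_\sigma}$. Integrating in time, we see that $(\tau+\ii0-H)^{-1}$ is bounded from $H^j_3$ to $H^j_{-3}$, uniformly for $|\tau|\ge m$. We see also that the spectral density
\[
\sE(\tau)=\frac1{2\pi}\int_\R e^{\ii t(\tau-H)}\Pc\,dt\ \ge 0
\]
is bounded and uniformly continuous in $\tau$, with values in the bounded operators from $L^2_3$ to $L^2_{-3}$.

\subsection{The resolution of small solutions}

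For $z=(z_0,z_1)\in\C^2$ we write $I=(I_0,I_1)=(|z_0|^2,|z_1|^2)$. We first describe the possible limits.

\begin{theorem}[Invariant tori]\label{T:tori}
There are $\e_0,c_0>0$, a map $z\mapsto\Psi[z]$ of class $C^1$ from $\{|z|<\e_0\}$ to $e^{-c_0\la x\ra}H^4$, and real analytic functions $\omega_0,\omega_1,\Gamma$ of $I$, with the following properties.
\begin{itemize}
\item[(i)] $\Psi[e^{\ii\theta}z]=e^{\ii\theta}\Psi[z]$, $\ \Psi[z]=z_0\phi_0+z_1\phi_1+O(|z|^3)$, and $\omega_j=\lambda_j+O(|z|^2)$.
\item[(ii)] If $\Gamma(I)=0$, then
\begin{equation}\label{E:torus}
t\mapsto\Psi\big[e^{-\ii\omega_0(I)t}z_0,\;e^{-\ii\omega_1(I)t}z_1\big]
\end{equation}
is a solution of \eqref{NLD}.
\item[(iii)] Let $\cV$ be the zero set of $\Gamma$ in the triangle $\{I_0,I_1\ge0,\ I_0+I_1<\e_0^2\}$. Either $\cV$ is the whole triangle, or it consists of the two axes and of finitely many analytic arcs, possibly none, ending at the origin.
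\end{itemize}
\end{theorem}

On the axes, \eqref{E:torus} is a standing wave. Off the axes it is quasi-periodic with two frequencies. Our main result says that these solutions attract all the small ones.

\begin{theorem}[Resolution]\label{T:main}
There are $\e_1,C>0$ such that the following holds. If $\|\psi(0)\|_{H^4}\le\e_1$, the solution of \eqref{NLD} is global and
\[
\sup_{t\in\R}\|\psi(t)\|_{H^4}\le C\|\psi(0)\|_{H^4}.
\]
Moreover, there are $I^+\in\cV$, $\eta_+\in H^4$ and real $C^1$ functions $\theta_0,\theta_1$ such that, as $t\to+\infty$, we have $\dot\theta_j(t)\to\omega_j(I^+)$ and
\[
\Big\|\psi(t)-\Psi\Big[\sqrt{I_0^+}\,e^{-\ii\theta_0(t)},\sqrt{I_1^+}\,e^{-\ii\theta_1(t)}\Big]-e^{-\ii tD_m}\eta_+\Big\|_{H^4}\to0 .
\]
The same holds as $t\to-\infty$.
\end{theorem}

\begin{corollary}\label{C:main}
Consider the solutions with $\|\psi(0)\|_{H^4}\le\e_1$.
\begin{itemize}
\item[(i)] If $\{\psi(t):t\in\R\}$ is relatively compact in $L^2$, then $\psi$ is one of the solutions \eqref{E:torus}, with $I\in\cV$.
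\item[(ii)] All these solutions are asymptotic to a standing wave, possibly zero, plus a free wave if and only if $\cV$ is reduced to the axes.
\item[(iii)] If $\cV$ is the whole triangle, each small torus $\{\Psi[z]:|z_j|^2=I_j\}$ is orbitally stable in $H^4$.
\end{itemize}
\end{corollary}

The classical golden rule implies that $\cV$ is reduced to the axes. In fact the nonvanishing of any one of infinitely many coefficients is enough; see Remark \ref{R:FGR}. The next result shows that the opposite situation occurs for the standard cubic nonlinearity.

\begin{theorem}[Absence of damping]\label{T:ex}
Let $F(\psi)=\frac14(\psi^*\beta\psi)^2$, and let $\lambda\in(0,m)$ be such that $m/\lambda$ is not an odd integer. There is a potential satisfying Assumptions \ref{A1}--\ref{A3}, with $\lambda_0=-\lambda$ and $\lambda_1=\lambda$, for which $\cV$ is the whole triangle.
\end{theorem}

For $\lambda<m/3$ this equation satisfies all the hypotheses of \cite[Theorem 1.3]{Bou06}. Its small standing waves are orbitally stable, but arbitrarily close to each of them there are solutions which never relax to a standing wave. This is the counterexample asked for in \cite{Bou06}.

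\begin{remark}
The method has three limits. With three or more eigenvalues, the harmonics are in general dense in $\R$, and we have no convergent profile. We do not treat the case $\tau_n=\pm m$, which is also excluded in \cite{CT16}. Finally, we do not know whether analyticity can be removed: it is what prevents very high harmonics from carrying a large Sobolev norm together with very little charge. In particular, Theorem \ref{T:main} does not contain the result of \cite{CT16}.
\end{remark}

\section{Division by the Dirac operator}\label{S:div}

We look for solutions of the form $e^{-\ii\omega_0t}U((\omega_1-\omega_0)t,x)$, with $U$ periodic in its first variable. Their harmonics have frequencies $\omega_0+n(\omega_1-\omega_0)$. If $\omega_1-\omega_0$ becomes complex, these move arbitrarily far from the real axis as $n$ grows, which is an obstacle to analytic dependence. We therefore freeze this difference by a dilation. Set
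\[
s=\frac{\Omega}{\omega_1-\omega_0},\qquad \upsilon=s\omega_0,\qquad U(\theta,sx)=W(\theta,x)=\sum_{n\in\Z}W_n(x)e^{-\ii n\theta}.
\]
With $p=(\upsilon,s)$, equation \eqref{NLD} becomes $T_n(p)W_n=s\,[\nabla F(W)]_n$ for all $n$, where
\[
T_n(p)=\upsilon+n\Omega-H_s,\qquad H_s=D_{sm}+V_s,\qquad V_s=sV(s\,\cdot).
\]
The parameter $p$ stays near $p_0=(\lambda_0,1)$. For real $s$, the operator $H_s$ is unitarily equivalent to $sH$, and we call $\sE_s$ its spectral density.

Let $X^j_{b,n}$ be the space with norm
\[
\|f\|_{j,b,n}^2=\sum_{i\le j}\la n\ra^{2(j-i)}\|e^{b\la x\ra}f\|_{H^i}^2 .
\]
The Hilbert sum of these spaces over $n\in\Z$ is $X^j_b=e^{-b\la x\ra}H^j(\T\times\R^3)$. We fix $N=8$.

For radiating $n$, the equation $T_n(p)u=f$ has in general no localized solution. The next proposition solves it up to a remainder which is controlled by the radiated amplitude $A_nf$. It loses part of the exponential decay but no derivative.

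\begin{proposition}[Division with remainder]\label{P:div}
Let $c>0$ be small enough. There is a complex neighbourhood $\mathcal U$ of $p_0$ with the following property. For each radiating $n$ there are a connected open set $U_n\subset\C^3$, a compact spherical shell $K_n\subset U_n\cap\R^3$, and linear operators
\[
L_n(p):X^N_{3c,n}\to X^N_{c,n},\qquad A_n(p):X^N_{3c,n}\to\Sigma_n,
\]
where $\Sigma_n$ is the space of square integrable holomorphic maps $U_n\to\C^4$. These operators are holomorphic in $p\in\mathcal U$, and bounded uniformly in $n$ and $p$. For real $p\in\mathcal U$,
\begin{align}
\|f-T_n(p)L_n(p)f\|_{N-1,c,n}&\le C\|A_n(p)f\|_{\Sigma_n},\label{E:div1}\\
\|A_n(p)f\|_{L^2(K_n)}^2&\le C_n\la f,\sE_s(\upsilon+n\Omega)f\ra,\label{E:div2}
\end{align}
where $C$ does not depend on $n$.
\end{proposition}

In the proof we write
\[
\tau=\upsilon+n\Omega,\qquad \mu=sm,\qquad k=\sqrt{\tau^2-\mu^2},
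\]
and $k_n>0$ is the value of $k$ at $p_0$. By Assumption \ref{A3}, $k_n$ is comparable to $\la n\ra$ and $|k-k_n|\lesssim|p-p_0|$, uniformly in the radiating $n$. We put $\kappa=\frac1{20}\min(1,\inf_n k_n)$. We choose $c$ small with respect to $\kappa$ and $a$, and then $\mathcal U$ so that $|k-k_n|$ is small with respect to $c$. Unless they carry an index $n$, constants are independent of $n$ and $p$.

\subsection{Step 1: The free operator}

Let $\cT_b=\{\zeta\in\C^3:|\Im\zeta|<b\}$. Plancherel's formula, applied on each plane $\Im\zeta={\rm const}$, gives
\begin{equation}\label{E:PW}
\|f\|_{j,c,n}\lesssim\big\|(\la n\ra+|\zeta|)^j\hat f\big\|_{L^2(\cT_{5c/4})},\qquad
\big\|(\la n\ra+|\zeta|)^j\hat f\big\|_{L^2(\cT_{3c})}\lesssim\|f\|_{j,3c,n}.
\end{equation}
Every holomorphic function for which the right side of the first inequality is finite is such a Fourier transform $\hat f$. We write $\zeta^2=\zeta\cdot\zeta$ and
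\[
h(\zeta)=\alpha\cdot\zeta+\mu\beta,\qquad w_n(\zeta)=(\la n\ra^2+\zeta^2)^{N/2}.
\]
Then $(\tau-h)(\tau+h)=k^2-\zeta^2$, and $|w_n|$ is comparable to $(\la n\ra+|\zeta|)^N$ on $\cT_{3c}$. We set
\[
U_n=\big\{\zeta\in\cT_{5c/4}:\big||\Re\zeta|-k_n\big|<2\kappa\big\},\qquad K_n=\big\{\xi\in\R^3:\big||\xi|-k_n\big|\le\kappa\big\}.
\]

For $\zeta=\xi+\ii\xi'\in U_n$, let $\varpi=\zeta/\sqrt{\zeta^2}$ and $\zeta_k=k\varpi$. The point $\zeta_k$ lies on the complex sphere $\zeta^2=k^2$. If $\xi'_\perp$ is the component of $\xi'$ orthogonal to $\xi$, Taylor's formula gives
\[
\Im\zeta_k=\frac{k_n}{|\xi|}\,\xi'_\perp+O\big(|k-k_n|+c^2/\kappa\big).
\]
Since $k_n/|\xi|\le10/9$, we get $\zeta_k\in\cT_{2c}$. Also $\zeta_k-\zeta=(k-\sqrt{\zeta^2})\varpi$ has modulus at most $1$.

Let $\chi(\zeta)=\chi_0\big((|\Re\zeta|-k_n)/\kappa\big)$, where $\chi_0\in C_0^\infty(-2,2)$ equals $1$ on $[-1,1]$. Wherever $\chi\ne1$, we have
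\begin{equation}\label{E:ell}
|k^2-\zeta^2|\ge|\Re(k^2-\zeta^2)|\gtrsim\la n\ra+|\zeta| .
\end{equation}

Given $g\in X^N_{3c,n}$, put $G=(\tau+h)w_n\hat g$ and define
\begin{equation}\label{E:defq}
(A_n^0g)(\zeta)=\frac{G(\zeta_k)}{\la n\ra}\ \text{ on }U_n,\qquad
q(\zeta)=\frac{G(\zeta)-\chi(\zeta)G(\zeta_k)}{k^2-\zeta^2}\ \text{ on }\cT_{5c/4}.
\end{equation}
The function $q$ is smooth, because its numerator vanishes on the complex sphere. Let $M(\xi)$ be the supremum of $|w_n\hat g(\zeta)|$ for $|\Im\zeta|\le5c/2$ and $|\Re\zeta-\xi|\le2$. By the mean value inequality and \eqref{E:PW}, $\|M\|_{L^2(\R^3)}\lesssim\|g\|_{N,3c,n}$.

Where $\chi=1$, Cauchy's inequality on the segment $[\zeta,\zeta_k]$ gives
\[
|G(\zeta)-G(\zeta_k)|\lesssim\la n\ra\,\big|k-\sqrt{\zeta^2}\big|\,M(\Re\zeta),
\]
and $|k+\sqrt{\zeta^2}|\gtrsim\la n\ra$. Elsewhere we use \eqref{E:ell}. We find that $|q|$ and $|A_n^0g|$ are bounded by $CM(\Re\zeta)$, so that
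\begin{equation}\label{E:qbound}
\|q\|_{L^2(\cT_{5c/4})}+\|A_n^0g\|_{\Sigma_n}\lesssim\|g\|_{N,3c,n}.
\end{equation}

Let $\Pi$ be the orthogonal projector of $L^2(\cT_{5c/4})$ onto its holomorphic elements. We define $u=L_n^0g$ by
\[
\hat u=w_n^{-1}\,\Pi q .
\]
By \eqref{E:PW} and \eqref{E:qbound}, $L^0_n$ is uniformly bounded from $X^N_{3c,n}$ to $X^N_{c,n}$. The expressions \eqref{E:defq} are holomorphic in $p$, while $\chi$ and $\Pi$ do not depend on $p$. Hence $L_n^0$ and $A_n^0$ are holomorphic in $p$.

We now estimate the remainder $\rho=g-(\tau-D_\mu)u$. Since $(\tau-h(\zeta_k))G(\zeta_k)=0$, we have
\[
(\tau-h(\zeta))G(\zeta_k)=\big(k-\sqrt{\zeta^2}\big)(\alpha\cdot\varpi)G(\zeta_k).
\]
Therefore
\begin{equation}\label{E:rho}
w_n\hat\rho=\chi\,\frac{(\alpha\cdot\varpi)G(\zeta_k)}{k+\sqrt{\zeta^2}}+(\tau-h)(1-\Pi)q .
\end{equation}
The tube is convex, and on it the function $|\Im\zeta|^2$ is bounded and uniformly strictly plurisubharmonic. By H\"ormander's estimate \cite[Lemma 4.4.1]{Hor90}, every $\bar\partial$-closed $(0,1)$-form in $L^2$ of the tube is of the form $\bar\partial v$, with the $L^2$ norm of $v$ bounded by a constant times that of the form. It follows that $\|(1-\Pi)q\|_{L^2}\lesssim\|\bar\partial q\|_{L^2}$. But
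\[
\bar\partial q=-\frac{G(\zeta_k)}{k^2-\zeta^2}\,\bar\partial\chi ,
\]
so $\|\bar\partial q\|_{L^2}\lesssim\|A_n^0g\|_{\Sigma_n}$ by \eqref{E:ell}. With \eqref{E:rho} and \eqref{E:PW}, we have proved
\begin{equation}\label{E:free}
g=(\tau-D_\mu)L_n^0g+\rho,\qquad \|\rho\|_{N-1,c,n}\lesssim\|A_n^0g\|_{\Sigma_n}.
\end{equation}

\subsection{Step 2: End of the proof of Proposition \ref{P:div}}

For real $p$, the outgoing resolvent $R_0=(\tau+\ii0-D_\mu)^{-1}$ is the product of $-(\tau+D_\mu)$ with the convolution by $e^{\pm\ii k|x|}/(4\pi|x|)$, where $\pm$ is the sign of $\tau_n$. This formula extends $R_0$ holomorphically to $\mathcal U$, as a uniformly bounded operator from $X^j_{c,n}$ to $X^j_{-c,n}$. We recall the standard reason. The convolution equals
\[
\int_0^\infty e^{\pm\ii kt}\,\frac{\sin(t\sqrt{-\Delta})}{\sqrt{-\Delta}}\,dt .
\]
By Huygens' principle, the wave propagator and its first derivatives are $O(e^{-3ct/4})$ between the weights $e^{-c\la x\ra}$. The factor $\tau$ is absorbed by one integration by parts in $t$.

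Consequently $V_sR_0$ is holomorphic and uniformly bounded on $X^N_{3c,n}$. At $p=p_0$, the operator $1-VR_0$ has the inverse $1+V(\tau_n+\ii0-H)^{-1}$, which is bounded uniformly in $n$ by Proposition \ref{P:decay}. By Cauchy's inequality and a Neumann series, $1-V_sR_0$ has a uniformly bounded holomorphic inverse on a smaller neighbourhood $\mathcal U$, independent of $n$. We set
\[
g=(1-V_sR_0)^{-1}f,\qquad L_n(p)f=L_n^0g,\qquad A_n(p)f=A_n^0g .
\]

Let $p$ be real and $u=L_n(p)f$. Since $u$ is localized, \eqref{E:free} gives $R_0g=u+R_0\rho$. Hence
\[
f=g-V_sR_0g=T_n(p)u+(1-V_sR_0)\rho ,
\]
and \eqref{E:div1} follows from \eqref{E:free}.

Next, $(\tau+\ii0-H_s)^{-1}f=R_0g$ and $\la V_sR_0g,R_0g\ra$ is real. On the real sphere $|\xi|=k$, the matrix $(\tau+h(\xi))/(2\tau)$ is the eigenprojector of $h(\xi)$ for the eigenvalue $\tau$. Thus
\[
\la f,\sE_s(\tau)f\ra=-\frac1\pi\Im\la g,R_0g\ra=c(\tau,\mu)\int_{|\xi|=k}\big|(\tau+h(\xi))\hat g(\xi)\big|^2dS(\xi),
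\]
where $c(\tau,\mu)$ is positive and continuous. By \eqref{E:defq}, this implies \eqref{E:div2}. \qed

\medskip

It remains to define $L_n(p)$ for the finitely many $n$ with $|\tau_n|<m$. Analytic perturbation theory provides normalized eigenvectors $\phi_j^s$ of $H_s$, with eigenvalues $s\lambda_j$, which are real analytic in $s$ and satisfy $\phi_j^1=\phi_j$. For $n\ne0,1$ we take $L_n(p)=T_n(p)^{-1}$. For $n=j\in\{0,1\}$ we take the inverse of $T_j(p)$ on $\{\phi_j^s\}^\perp$, extended by zero on $\phi_j^s$. If $c$ is small, conjugation by $e^{3c\la x\ra}$ is a small bounded perturbation of $H_s$. So these vectors and operators are analytic in $X^N_{3c,n}$, by the usual Combes--Thomas argument. From now on $p$ is real, and
\[
L(p)=\bigoplus_{n\in\Z}L_n(p):X^N_{3c}\to X^N_c
\]
is a real analytic family of bounded operators.

\section{Proof of Theorem \ref{T:tori}: the profile and its defect}\label{S:profile}

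\subsection{Construction of the profile}

The space $H^N(\T\times\R^3)$ is an algebra, and $\nabla F$ is a sum of cubic monomials in $(\psi,\bar\psi)$ multiplied by analytic functions. Hence $W\mapsto\nabla F(W)$ is real analytic from a ball of $X^N_c$ to $X^N_{3c}$, and it is $O(\|W\|^3)$. This gain of decay compensates the loss in $L(p)$. By the analytic implicit function theorem, the equation
\begin{equation}\label{E:fix}
W=z_0\phi_0^s+z_1\phi_1^se^{-\ii\theta}+sL(p)\nabla F(W)
\end{equation}
has a unique small solution $W(z,p)\in X^N_c$, which is real analytic in $(z,p)$ near $(0,p_0)$.

By gauge invariance and uniqueness, replacing $z_j$ by $e^{-\ii\theta_j}z_j$ multiplies $W_n$ and $[\nabla F(W)]_n$ by $e^{-\ii((1-n)\theta_0+n\theta_1)}$. A real analytic function of $z$ with this property is the product of an analytic function of $I$ with the monomial
\begin{equation}\label{E:mono}
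z^{(n)}=z_1^n\bar z_0^{\,n-1}\quad(n\ge1),\qquad z^{(n)}=z_0^{1-n}\bar z_1^{\,-n}\quad(n\le0).
\end{equation}
In particular, for $j=0,1$,
\[
s\la\phi_j^s,[\nabla F(W)]_j\ra=z_j\gamma_j(I,p),
\]
with $\gamma_j$ analytic and $O(|I|)$. We determine $p$ by the two real equations
\[
\upsilon+j\Omega-s\lambda_j=\Re\gamma_j(I,p),\qquad j=0,1 .
\]
Their Jacobian in $(\upsilon,s)$ at $I=0$ is $\lambda_0-\lambda_1\ne0$. They give an analytic function $p(I)=p_0+O(|I|)$, which we insert everywhere. We put
\[
\omega_0=\frac\upsilon s,\qquad\omega_1=\frac{\upsilon+\Omega}s,\qquad\omega^{(n)}=(1-n)\omega_0+n\omega_1 .
\]

The \emph{defect} is the element $R(z)$ of $X^{N-1}_c$ with harmonics
\[
R_n=T_n(p)W_n-s[\nabla F(W)]_n .
\]
It is real analytic in $z$ and is $O(|z|^3)$. We set $\varrho(z)=\|R(z)\|_{X^{N-1}_c}$. The function $\varrho^2$ is analytic and invariant under the two rotations, so $\varrho^2=\Gamma(I)$ with $\Gamma$ analytic.

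Returning to the original variables, we define
\[
\Psi[z](x)=W(0,x/s),\qquad r_n[z](x)=s^{-1}R_n(x/s),\qquad r=\sum_nr_n ,
\]
and $X(z)=(-\ii\omega_0z_0,-\ii\omega_1z_1)$. We write $d$ for the real differential in $z$. The transformation rule of the harmonics gives
\begin{equation}\label{E:prof}
\ii\,d\Psi[z]X(z)=H\Psi[z]+\nabla F(\Psi[z])+r[z],\qquad \ii\,dr_n[z]X(z)=\omega^{(n)}r_n[z].
\end{equation}
Let $c_0=c/2$ and $\|f\|_*=\|e^{c_0\la x\ra}f\|_{H^4}$. The trace at $\theta=0$ and the differentiation of the dilation each cost at most one derivative. Since $N=8$, the maps $\Psi$ and $r_n$ are $C^1$ for this norm, and
\begin{gather}
\Psi[z]=z_0\phi_0+z_1\phi_1+\widetilde\Psi[z],\qquad \|\widetilde\Psi\|_*\lesssim|z|^3,\qquad\|d\widetilde\Psi\|_*\lesssim|z|^2,\label{E:Psi}\\
\sum_n\la n\ra\|r_n\|_*\lesssim\varrho\lesssim|z|^3,\qquad\sum_n\|dr_n\|_*\lesssim|z|^2 .\label{E:r}
\end{gather}

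\subsection{Finitely many harmonics control the defect}

For radiating $n$, let $a_n(z)=A_n(p)\big(s[\nabla F(W)]_n\big)$. By Proposition \ref{P:div}, the sequence $a(z)=(a_n(z))_n$ is a real analytic function of $z$ with values in the Hilbert sum $\Sigma=\bigoplus_n\Sigma_n$.

\begin{lemma}\label{L:noether}
One has $\varrho(z)\lesssim\|a(z)\|_\Sigma$.
\end{lemma}

\begin{proof}
Let $R^{\rm rad}$ and $W^{\rm rad}$ be the sums of the radiating harmonics. By \eqref{E:fix} and \eqref{E:div1}, we have $\|R^{\rm rad}\|_{X_c^{N-1}}\lesssim\|a\|_\Sigma$. The other harmonics of $R$ vanish, except
\[
R_j=-\ii(\Im\gamma_j)z_j\phi_j^s,\qquad j=0,1.
\]
The operator $\bigoplus_nT_n(p)$ is symmetric and commutes with $\partial_\theta$. Moreover, $\Im\big(W^*\nabla F(W)\big)=0$ by gauge invariance, and $\Re\big((\partial_\theta W)^*\nabla F(W)\big)=\partial_\theta F(W)$ has mean zero. Therefore
\[
\sum_n\Im\la W_n,R_n\ra=\sum_nn\Im\la W_n,R_n\ra=0 .
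\]
Since $\la\phi_j^s,W_j\ra=z_j$, these identities read
\[
|z_0|^2\Im\gamma_0=\sum_{n\ {\rm radiating}}(1-n)\Im\la W_n,R_n\ra,\qquad
|z_1|^2\Im\gamma_1=\sum_{n\ {\rm radiating}}n\Im\la W_n,R_n\ra .
\]
By \eqref{E:mono}, $W^{\rm rad}$ vanishes on both axes, so its norm in $X_c^N$ is $O(|z_j|)$ for $j=0$ and for $j=1$. We conclude that $|z_j\Im\gamma_j|\lesssim\|R^{\rm rad}\|_{X_c^{N-1}}$.
\end{proof}

The next lemma is our substitute for the golden rule.

\begin{lemma}\label{L:ideal}
Let $a$ be a real analytic map from a neighbourhood of $0\in\R^d$ to a Hilbert space $\Sigma$. Let $(S_n)$ be a countable family of bounded operators from $\Sigma$ to Hilbert spaces, with $\bigcap_n\ker S_n=\{0\}$. There are a finite set $\mathcal K$ of indices and $C>0$ such that, for all $x$ near $0$,
\[
\|a(x)\|\le C\sum_{n\in\mathcal K}\|S_na(x)\| .
\]
\end{lemma}

\begin{proof}
We regard all the spaces as real. For $e\in\Sigma$, let $a_e$ be the germ of $\la e,a(\cdot)\ra$ in the local ring $\mathcal O$ of convergent real power series. Let $\mathfrak m$ be the maximal ideal of $\mathcal O$, and $\mathfrak J$ the ideal generated by the $a_e$ with $e\in\bigcup_n{\rm Ran}\,S_n^*$. As $\mathcal O$ is Noetherian, finitely many of these germs, say $a_{e_1},\dots,a_{e_l}$, generate $\mathfrak J$.

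The ranges of the $S_n^*$ span a dense subspace of $\Sigma$. The Taylor coefficients of $a_e$ depend continuously on $e$, and $\mathcal O/\mathfrak m^i$ is finite dimensional. Hence $a_e\in\mathfrak J+\mathfrak m^i$ for every $e\in\Sigma$ and every $i$. By Krull's intersection theorem, $a_e\in\mathfrak J$.

It follows that $\Sigma$ is the union, over large integers $i$, of the sets
\[
\Big\{e\in\Sigma:\ |a_e(x)|\le i\sum_{j\le l}|a_{e_j}(x)|\ \text{ for }|x|\le1/i\Big\}.
\]
These sets are closed, convex and symmetric. By Baire's theorem, one of them contains a ball centred at $0$. Taking the supremum over this ball gives $\|a(x)\|\lesssim\sum_{j\le l}|a_{e_j}(x)|$ near $0$. Each $e_j$ lies in the range of some $S_n^*$, which proves the lemma.
\end{proof}

\begin{proposition}[Coercivity]\label{P:coer}
There is a finite set $\mathcal K$ of radiating integers such that, for $z$ small enough,
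\[
\varrho(z)^2\le C\sum_{n\in\mathcal K}\la r_n[z],\sE(\tau_n)r_n[z]\ra .
\]
\end{proposition}

\begin{proof}
Let $S_n:\Sigma\to L^2(K_n)$ be the restriction of the $n$th component to $K_n$. A holomorphic function on $U_n$ which vanishes on $K_n$ is zero. So Lemma \ref{L:ideal} applies. Together with Lemma \ref{L:noether} and \eqref{E:div2}, it gives
\[
\varrho^2\lesssim\sum_{n\in\mathcal K}\la f_n,\sE_s(\upsilon+n\Omega)f_n\ra,\qquad f_n=s[\nabla F(W)]_n .
\]
Since $W_n$ is localized, $\sE_s(\upsilon+n\Omega)T_n(p)W_n=0$, and we may replace $f_n$ by $R_n$. Undoing the dilation, we obtain
\[
\varrho^2\lesssim\sum_{n\in\mathcal K}\la r_n,\sE(\omega^{(n)})r_n\ra .
\]
By \eqref{E:r} and the continuity of $\sE$, replacing $\omega^{(n)}$ by $\tau_n$ changes this finite sum by $o(\varrho^2)$ as $z\to0$. This error is absorbed by the left side.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T:tori}]
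Property (i) follows from the construction, and (ii) from \eqref{E:prof}. On the axes, $a(z)=0$ by \eqref{E:mono}, so $\Gamma=0$ there by Lemma \ref{L:noether}. Finally, by Puiseux's theorem, the zero set of a nonzero real analytic function near the origin of $\R^2$ is a finite union of analytic arcs ending at the origin. This gives (iii), after a reduction of $\e_0$.
\end{proof}

\begin{remark}\label{R:FGR}
By \eqref{E:mono}, $R_n=z^{(n)}\widetilde R_n(I)$ with $\widetilde R_n$ analytic. If $\widetilde R_n(0)\ne0$ for one radiating $n$, however large, then $\cV$ is reduced to the axes near the origin. For example, suppose that $2\lambda_1-\lambda_0>m$, and let $G$ be the coefficient of $z_1^2\bar z_0$ in $\nabla F(z_0\phi_0+z_1\phi_1)$. Then $\widetilde R_2(0)\neq0$ if and only if $\la G,\sE(\tau_2)G\ra>0$, which is the classical golden rule. Proposition \ref{P:coer} requires none of these conditions.
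\end{remark}

\section{Proof of Theorem \ref{T:main}: the stabilization}\label{S:stab}

Since $H^4$ is an algebra, \eqref{NLD} is locally well posed for small data in $H^4$, and solutions continue as long as they remain small. They conserve the charge and the energy
\[
\mathcal Q(\psi)=\|\psi\|_{L^2}^2,\qquad\mathcal E(\psi)=\la\psi,H\psi\ra+2\int F(\psi)\,dx .
\]

\subsection{Step 1: Decomposition of the solution}

By \eqref{E:Psi}, the map $z\mapsto(\la\phi_j,\Psi[z]\ra)_{j=0,1}$ is a local diffeomorphism at $0$. Hence a small solution can be written uniquely as
\begin{equation}\label{E:dec}
\psi=\Psi[z]+\eta,\qquad\Pc\eta=\eta,\qquad |z|+\|\eta\|_{H^i}\lesssim\|\psi\|_{H^i}\quad(i=0,4).
\end{equation}
Let $y=\dot z-X(z)$, and write $\varrho(t)$ for $\varrho(z(t))$. By \eqref{E:prof},
\begin{equation}\label{E:eta0}
\ii\partial_t\eta=H\eta+\nabla F(\Psi+\eta)-\nabla F(\Psi)-r[z]-\ii\,d\Psi[z]y .
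\end{equation}
On an interval $J=[t_1,t_2]$, we set
\[
Y=\|\eta\|_{L^\infty(J,H^4)}+\|\eta\|_{L^2(J,H^4_{-3})}+\|\eta\|_{L^2(J,L^\infty)} .
\]
We assume for the moment that
\begin{equation}\label{E:boot}
\sup_J|z|\le\e,\qquad Y\le\e,
\end{equation}
where $\e$ is a small constant. The constants below do not depend on $\e$ or $J$.

The exponential decay of $\Psi$ and the usual product estimates give
\[
\|\nabla F(\Psi+\eta)-\nabla F(\Psi)-\nabla F(\eta)\|_{H^4_3}\lesssim\e^2\|\eta\|_{H^4_{-3}},\qquad
\|\nabla F(\eta)\|_{H^4}\lesssim\|\eta\|_{L^\infty}^2\|\eta\|_{H^4}.
\]
Taking the scalar product of \eqref{E:eta0} with $\phi_0$ and $\phi_1$, we find
\begin{equation}\label{E:mod}
|y|\lesssim\varrho+\e^2\|\eta\|_{H^4_{-3}} .
\end{equation}
We now apply $\Pc$ to \eqref{E:eta0}, noting that $\Pc d\Psi=\Pc d\widetilde\Psi$. With $G_2=\Pc\nabla F(\eta)$, this gives
\begin{equation}\label{E:eta}
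\ii\partial_t\eta=H\eta-\Pc r[z]+G_1+G_2,\qquad
\|G_1\|_{L^2H^4_3}+\|G_2\|_{L^1H^4}\lesssim\e^2\big(Y+\|\varrho\|_{L^2(J)}\big).
\end{equation}

\subsection{Step 2: Estimate of the dispersive part}

\begin{lemma}\label{L:disp}
Under \eqref{E:boot}, $Y\lesssim\|\eta(t_1)\|_{H^4}+\|\varrho\|_{L^2(J)}$.
\end{lemma}

\begin{proof}
By Proposition \ref{P:decay}, Young's inequality and a $TT^*$ argument, the map $f\mapsto e^{-\ii tH}\Pc f$ is bounded from $L^2$ to $L^2_tL^2_{-3}$. Commuting with powers of $H$, we obtain this estimate and its dual at the level of $H^4$. The Duhamel operator maps $L^2H^4_3$ to $L^2H^4_{-3}$ by Young's inequality, and $L^1H^4$ to $L^2H^4_{-3}$ by Minkowski's inequality. This bounds the first two terms of $Y$ by a constant times
\begin{equation}\label{E:rhs}
\|\eta(t_1)\|_{H^4}+\|G_1-\Pc r\|_{L^2H^4_3}+\|G_2\|_{L^1H^4}.
\end{equation}

For the third term, we view \eqref{E:eta} as a free Dirac equation with the additional source $V\eta\in L^2H^4_3$. The free dispersive estimates (see \cite[Theorem 3.1]{Bou06}) and Sobolev's embedding give
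\[
\|e^{-\ii tD_m}\|_{H^4_3\to L^\infty}+\|e^{-\ii tD_m}(1-\Delta)^{-4}\|_{L^1\to L^\infty}\lesssim\la t\ra^{-3/2}.
\]
The second bound and $TT^*$ yield $\|e^{-\ii tD_m}f\|_{L^2L^\infty}\lesssim\|f\|_{H^4}$, which handles the data and $G_2$. The first bound and Young's inequality handle the localized sources. So $Y$ is bounded by a constant times \eqref{E:rhs}. We conclude with \eqref{E:r} and \eqref{E:eta}, absorbing the term $\e^2Y$.
\end{proof}

\subsection{Step 3: The emitted charge controls the defect}

\begin{lemma}\label{L:flux}
Under \eqref{E:boot},
\[
\|\varrho\|_{L^2(J)}\lesssim\|\eta(t_1)\|_{L^2}+\|\eta(t_2)\|_{L^2}+\varrho(t_1)+\varrho(t_2)+\e^2Y .
\]
\end{lemma}

\begin{proof}
Put
\[
Z=\|\eta(t_1)\|_{L^2}+\|\eta(t_2)\|_{L^2}+\varrho(t_1)+\varrho(t_2)+\e^2\big(Y+\|\varrho\|_{L^2(J)}\big),
\]
and define
\[
f_n(\tau)=\int_Je^{\ii\tau t}r_n[z(t)]\,dt,\qquad f=\sum_nf_n .
\]
By the spectral theorem, Duhamel's formula for \eqref{E:eta}, and the dual estimate in the proof of Lemma \ref{L:disp},
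\begin{equation}\label{E:charge}
\int_\R\la f(\tau),\sE(\tau)f(\tau)\ra\,d\tau=\Big\|\int_Je^{\ii tH}\Pc r[z(t)]\,dt\Big\|_{L^2}^2\lesssim Z^2 .
\end{equation}

Next we show that $f_n$ is concentrated near $\tau_n$. By \eqref{E:prof},
\[
\Big(\ii\frac d{dt}-\tau_n\Big)r_n[z(t)]=e_n(t):=(\omega^{(n)}-\tau_n)r_n+\ii\,dr_n[z]y .
\]
We have $|\omega^{(n)}-\tau_n|\lesssim\la n\ra\e^2$. The bounds \eqref{E:r} and \eqref{E:mod} then give $\sum_n\|e_n\|_{L^2(J,L^2_3)}\lesssim Z$. An integration by parts shows that
\[
(\tau-\tau_n)f_n(\tau)=\int_Je^{\ii\tau t}e_n(t)\,dt-\ii\Big[e^{\ii\tau t}r_n[z(t)]\Big]_{t_1}^{t_2}.
\]
Let $0<\delta<\Omega/2$, so that the intervals $J_n=[\tau_n-\delta,\tau_n+\delta]$ are disjoint. By Plancherel's formula,
\begin{equation}\label{E:conc}
\sum_n\|f_n\|_{L^2(\R\setminus J_n,L^2_3)}\le C_\delta Z .
\end{equation}
In particular, $\|f-f_n\|_{L^2(J_n,L^2_3)}\le C_\delta Z$ for each $n$.

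Since $\sE\ge0$, we may restrict the integral in \eqref{E:charge} to $\bigcup_{n\in\mathcal K}J_n$. On $J_n$ we replace $f$ by $f_n$, and then $\sE(\tau)$ by $\sE(\tau_n)$. Finally we extend each integral to $\R$, using \eqref{E:conc} again. This gives
\[
\sum_{n\in\mathcal K}\int_\R\la f_n(\tau),\sE(\tau_n)f_n(\tau)\ra\,d\tau\le C_\delta Z^2+o(1)\,\|\varrho\|_{L^2(J)}^2 ,
\]
where $o(1)$ comes from the modulus of continuity of $\sE$ and tends to $0$ with $\delta$. By Plancherel's formula and Proposition \ref{P:coer}, the left side equals
\[
2\pi\sum_{n\in\mathcal K}\int_J\la r_n,\sE(\tau_n)r_n\ra\,dt\ \gtrsim\ \|\varrho\|^2_{L^2(J)} .
\]
We fix $\delta$ small and obtain $\|\varrho\|_{L^2(J)}\lesssim Z$. For $\e$ small, the term $\e^2\|\varrho\|_{L^2(J)}$ in $Z$ is absorbed.
\end{proof}

\subsection{Step 4: End of the proof of Theorem \ref{T:main}}

Lemmas \ref{L:disp} and \ref{L:flux} show that, once $\e$ is fixed small enough, \eqref{E:boot} implies
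\begin{equation}\label{E:apriori}
Y+\|\varrho\|_{L^2(J)}\lesssim\|\eta(t_1)\|_{H^4}+\|\eta(t_2)\|_{L^2}+\varrho(t_1)+\varrho(t_2).
\end{equation}
Take $t_1=0$. By conservation of charge and \eqref{E:dec}, we have $|z(t)|+\|\eta(t)\|_{L^2}\lesssim\|\psi(0)\|_{L^2}$. As $\varrho\lesssim|z|^3$, the right side of \eqref{E:apriori} is $O(\|\psi(0)\|_{H^4})$. If $\e_1\ll\e$, a continuity argument shows that the solution exists for all $t\ge0$. The same proof applies to $t\le0$. Thus, with $J=\R$,
\begin{equation}\label{E:global}
\sup_\R|z|+Y+\|\varrho\|_{L^2(\R)}\lesssim\|\psi(0)\|_{H^4}.
\end{equation}

By \eqref{E:eta}, we now have $(\ii\partial_t-D_m)\eta\in L^2H^4_3+L^1H^4$. The dual smoothing estimate for $D_m$ implies that $e^{\ii tD_m}\eta(t)$ has a limit $\eta_+$ in $H^4$ as $t\to+\infty$. By density, $\eta(t)\to0$ in $L^\infty\cap H^4_{-3}$. The function $\varrho(t)$ is Lipschitz and square integrable, so $\varrho(t)\to0$. Then $y(t)\to0$ by \eqref{E:mod}.

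It remains to prove that the actions converge. Since $\eta(t)$ is bounded in $H^4$ and tends to $0$ in $L^\infty$,
\[
\mathcal Q(\psi)=\mathcal Q(\Psi[z(t)])+\|\eta_+\|_{L^2}^2+o(1),\qquad
\mathcal E(\psi)=\mathcal E(\Psi[z(t)])+\la\eta_+,D_m\eta_+\ra+o(1).
\]
Hence $\mathcal Q(\Psi[z(t)])$ and $\mathcal E(\Psi[z(t)])$ converge.

Let $\overline{\mathcal Q}(I)$ and $\overline{\mathcal E}(I)$ be the averages of $\mathcal Q(\Psi[z])$ and $\mathcal E(\Psi[z])$ over the torus $|z_j|^2=I_j$. Written in terms of $W$ and $s$, these averages are analytic in $z$, and therefore in $I$. They satisfy
\[
\overline{\mathcal Q}=I_0+I_1+O(|I|^2),\qquad\overline{\mathcal E}=\lambda_0I_0+\lambda_1I_1+O(|I|^2),
\]
so $(\overline{\mathcal Q},\overline{\mathcal E})$ is a diffeomorphism near $0$. If $I\in\cV$, then $\mathcal Q$ and $\mathcal E$ are constant along \eqref{E:torus}. They are gauge invariant and $\omega_0\ne\omega_1$, so they are constant on the whole torus and equal to their averages.

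Every limit point of $z(t)$ satisfies $\varrho=0$. All the limit points of $I(t)$ thus belong to $\cV$ and have the same image by $(\overline{\mathcal Q},\overline{\mathcal E})$. Therefore $I(t)$ converges to some $I^+\in\cV$.

If $I_j^+>0$, we write $z_j=|z_j|e^{-\ii\theta_j}$ for large $t$, and $\dot\theta_j=\omega_j(I)-\Im(y_j/z_j)\to\omega_j(I^+)$. If $I_j^+=0$, we take $\theta_j=\omega_j(I^+)t$. The theorem follows from \eqref{E:dec}. \qed

\begin{proof}[Proof of Corollary \ref{C:main}]
(i) The family $\eta(t)$ is relatively compact in $L^2$ and tends weakly to $0$ as $t\to\pm\infty$. So both scattering states vanish, and $\|\eta(t)\|_{H^4}\to0$ in both directions. By \eqref{E:global}, we may use \eqref{E:apriori} on any interval. Letting $t_1\to-\infty$ and $t_2\to+\infty$, we get $\eta\equiv0$ and $\varrho\equiv0$. Then $y\equiv0$ by \eqref{E:mod}.

(ii) If $\cV$ is reduced to the axes, we apply Theorem \ref{T:main}. Otherwise, by Theorem \ref{T:tori}(iii), there are arbitrarily small solutions \eqref{E:torus} with $I_0I_1>0$. By (i), the small standing waves are the $\Psi[z]$ with $z_0z_1=0$. By uniqueness in \eqref{E:dec}, the former solutions stay at a positive distance from them.

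(iii) Here $\varrho\equiv0$, and Lemma \ref{L:disp} gives $\sup_t\|\eta(t)\|_{H^4}\lesssim\|\eta(0)\|_{H^4}$. The conserved pair $(\mathcal Q,\mathcal E)(\psi)$ differs from $(\overline{\mathcal Q},\overline{\mathcal E})(I(t))$ by $O(\|\eta(t)\|_{H^4})$. Hence $|I(t)-I(0)|\lesssim\|\eta(0)\|_{H^4}$.
\end{proof}

\section{Proof of Theorem \ref{T:ex}: a potential without damping}\label{S:ex}

We use the two-frequency solutions which Boussa\"id and Comech \cite{BoCo18} found in the Soler model. They come from charge conjugation. We need a potential which respects this symmetry and has only two eigenvalues, both simple and at a prescribed place. We obtain it from a zero mode of the massless operator, in the spirit of Loss and Yau \cite{LY86}.

\subsection{The potential}

After a constant unitary change of basis of $\C^4=\C^2\oplus\C^2$, we have
\[
D_m=\begin{pmatrix}\sigma\cdot P&m\\ m&-\sigma\cdot P\end{pmatrix},\qquad\beta=\begin{pmatrix}0&1\\1&0\end{pmatrix},
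\]
where $P=-\ii\nabla$ and $\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices. We take
\[
V=g\,v(x)^2\,{\rm diag}(-1,0,0,1),
\]
with $g>0$ and $v$ real.

To choose $v$, consider the compact self-adjoint operator $B=vP_3|P|^{-2}v$ on $L^2(\R^3,\C)$, first with $v=e^{-|x|^2}$. It is nonzero and anticommutes with complex conjugation, so its largest eigenvalue $b$ is positive. We can make this eigenvalue simple. Indeed, replace $v$ by $(1+\epsilon q)v$, where $q$ is a real polynomial times $e^{-|x|^2}$. If $(f_i)$ is an orthonormal basis of the eigenspace, the first order splitting is given by the matrix $2b\int q\bar f_if_j$. Suppose that the multiplicity is at least two and that this matrix is scalar for all $q$. Then $\bar f_1f_2=0$ and $|f_1|=|f_2|$ almost everywhere, which is impossible. Finitely many such perturbations thus make $b$ simple, and the resulting $V$ satisfies Assumption \ref{A1}.

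For $\tau\in[-m,m]$, we have $(D_m-\tau)^{-1}=(D_m+\tau)(|P|^2+m^2-\tau^2)^{-1}$. The compression of $D_m+\tau$ to the first and fourth components is the scalar operator $P_3+\tau$. Let
\[
B_m(\tau)=v\,\frac{P_3+\tau}{|P|^2+m^2-\tau^2}\,v .
\]
By the Birman--Schwinger principle, the eigenvectors of $H$ at $\tau\in(-m,m)$ correspond bijectively to the pairs $(f_1,f_4)$ such that
\begin{equation}\label{E:BS}
gB_m(\tau)f_1=f_1,\qquad gB_m(\tau)f_4=-f_4 .
\end{equation}
At $\tau=\pm m$, a nonzero solution of $H\psi=\tau\psi$ in $L^2_{-1}$ also gives a nonzero pair, since $L^2_{-1}$ contains no nonzero harmonic function. Complex conjugation turns $B_m(\tau)$ into $-B_m(-\tau)$. So the second equation at $\tau$ is equivalent to the first one at $-\tau$.

The family $B_m(\tau)$ is norm continuous on $[-m,m]$, and it tends to $B$ uniformly as $m\to0$. For small $m$, its largest eigenvalue $b_m(\tau)$ is therefore simple, and its other eigenvalues stay below $\min_\tau b_m(\tau)$. Moreover, $b_m$ is strictly increasing, because $B_m'(\tau)$ is a compression of $(D_m-\tau)^{-2}>0$.

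Given $\lambda\in(0,m)$, we choose $g=1/b_m(\lambda)$. Then \eqref{E:BS} has nonzero solutions only for $\tau=\pm\lambda$, and in each case they form a line. There is no eigenvalue outside $[-m,m]$, by \cite{BG87}. Since $\tau_n=(2n-1)\lambda\neq\pm m$, Assumptions \ref{A2} and \ref{A3} hold. A dilation preserves the ratio $\lambda/m$ and brings $m$ to any prescribed value.

\subsection{The quasi-periodic solutions}

Define the antilinear isometry $\mathcal C(\psi',\psi'')=(\sigma_2\overline{\psi''},-\sigma_2\overline{\psi'})$ of $\C^2\oplus\C^2$. It anticommutes with $D_m$, $\beta$ and $V$, so we may take $\phi_0=\mathcal C\phi_1$. As $\sigma_2$ is antisymmetric, we have the pointwise identities
\begin{equation}\label{E:C}
\varphi^*\beta\,\mathcal C\varphi=0,\qquad(\mathcal C\varphi)^*\beta\,\mathcal C\varphi=-\varphi^*\beta\varphi .
\end{equation}
For small $\nu\in\R$, the implicit function theorem gives $\varphi=\phi_1+O(\nu)$ in $H^4$ and a real $\omega=\lambda+O(\nu)$, smooth in $\nu$, such that
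\[
\big(H+\nu(\varphi^*\beta\varphi)\beta\big)\varphi=\omega\varphi .
\]
Then $\mathcal C\varphi$ is an eigenvector of the same operator, with eigenvalue $-\omega$. For small $(\zeta_0,\zeta_1)\in\C^2$, take $\nu=|\zeta_1|^2-|\zeta_0|^2$ and
\[
\psi(t)=\zeta_0e^{\ii\omega t}\mathcal C\varphi+\zeta_1e^{-\ii\omega t}\varphi .
\]
By \eqref{E:C}, $\psi^*\beta\psi=\nu\,\varphi^*\beta\varphi$. Since $\nabla F(\psi)=(\psi^*\beta\psi)\beta\psi$, the function $\psi$ solves \eqref{NLD}.

Its orbit is relatively compact. By Corollary \ref{C:main}(i), $\psi(0)=\Psi[z]$ with $\Gamma(I)=0$. The map $(\zeta_0,\zeta_1)\mapsto(\la\phi_j,\psi(0)\ra)_{j=0,1}$ is a local diffeomorphism at $0$, so these $z$ fill a neighbourhood of the origin. Hence $\Gamma\equiv0$. \qed

\appendix
\section{The Schr\"odinger equation}

We consider on $\R^3$ the equation
\begin{equation}\label{E:NLS}
\ii\partial_t\psi=(-\Delta+V)\psi+g(|\psi|^2)\psi,
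\end{equation}
where $g$ is real analytic and real valued near $0$, with $g(0)=0$.

\begin{theorem}
Let $V$ be real valued and satisfy the analyticity and decay conditions of Assumption \ref{A1}. Suppose that $H=-\Delta+V$ has exactly two eigenvalues $\lambda_0<\lambda_1<0$, both simple, that $0$ is not a resonance, and that $\lambda_0+n(\lambda_1-\lambda_0)\ne0$ for all $n\in\Z$. Then Theorems \ref{T:tori} and \ref{T:main} and Corollary \ref{C:main} hold for \eqref{E:NLS}, with $-\Delta$ in place of $D_m$.
\end{theorem}

\begin{proof}
We list the changes. Proposition \ref{P:decay} is now due to Jensen and Kato \cite{JK79}, and the free dispersive bounds used in Lemma \ref{L:disp} hold for $e^{\ii t\Delta}$. The dilation becomes
\[
s^2=\frac{\Omega}{\omega_1-\omega_0},\qquad\upsilon=s^2\omega_0,\qquad H_s=-\Delta+s^2V(s\,\cdot).
\]
The factor $s$ in front of the nonlinearity, in the eigenvalues $s\lambda_j$, and in the formulas for $\omega_j$ and $r_n$ is replaced by $s^2$. We take $N=10$, and the defect is measured in $X^{N-2}_c$.

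The radiating integers are those with $\tau_n>0$, and $k=\sqrt\tau$. We still have $\inf k_n>0$ and $|k-k_n|\lesssim|p-p_0|$. In \eqref{E:defq} we take $G=w_n\hat g$ and $A_n^0g=G(\zeta_k)$. We have $|k+\sqrt{\zeta^2}|\gtrsim1$ on $U_n$, and $|k^2-\zeta^2|\gtrsim1$ where $\chi\ne1$. These two bounds give \eqref{E:qbound}. Formula \eqref{E:rho} becomes
\[
w_n\hat\rho=\chi\,G(\zeta_k)+(k^2-\zeta^2)(1-\Pi)q ,
\]
which gives \eqref{E:free} with $N-2$ in place of $N-1$. The second step of the proof of Proposition \ref{P:div} applies with $R_0=(\tau+\ii0+\Delta)^{-1}$.

There are now infinitely many non-radiating integers. For $n\ne0,1$, the corresponding $\tau_n$ stay at a fixed positive distance from the spectrum. So $T_n(p)^{-1}$ is analytic and uniformly bounded on $X^N_{3c,n}$ for small $c$. Sections \ref{S:profile} and \ref{S:stab} then apply without further change.
\end{proof}

\end{document}
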